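\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{THMC}{Theorem C}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{results}[thm]{Results}
\newtheorem{Q}[thm]{Question}

\renewcommand{\restriction}{\mathbin\upharpoonright}
\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\gch{\textup{GCH}}
\newcommand\fa{\textup{FA}(\mathbb B)}
\newcommand\K{\mathcal K}
\DeclareMathOperator{\chr}{Chr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\slow}{Slow}
\DeclareMathOperator{\taylor}{Taylor}

\title[Finite subgraphs at $\aleph_1$]{Finite subgraphs of graphs of size and chromatic number $\aleph_1$}
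\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, consistently, the chromatic numbers of the finite subgraphs of a graph of size and chromatic number $\aleph_1$ cannot grow arbitrarily slowly: a single computable function is an eventual bound for all such graphs. This answers a question of Lambie-Hanson, and shows that the Erd\H{o}s--Hajnal--Szemer\'edi problem for graphs of size $\aleph_1$ is independent of $\zfc$. The proof uses a generic club to attach a finite ladder to each vertex of an arbitrary graph on $\omega_1$. Either the ladders yield a countable coloring, or the graph contains one of countably many explicit families of finite graphs.

We also prove that Taylor's conjecture for graphs of size $\aleph_1$ is consistent, and hence independent. No large cardinals are used.
\end{abstract}
\maketitle

\section{Introduction}

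\begin{defn}
Let $\mathcal G$ be a graph whose chromatic number, $\chr(\mathcal G)$, is infinite. For $k<\omega$, let $f_{\mathcal G}(k)$ be the least number of vertices in a subgraph of $\mathcal G$ of chromatic number at least $k$.
\end{defn}

The de Bruijn--Erd\H{o}s theorem \cite{dBE} shows that $f_{\mathcal G}(k)$ is finite. For countable graphs nothing more can be said, since graphs of large girth make $f_{\mathcal G}$ grow as fast as one likes. An uncountably chromatic graph, however, contains every finite bipartite graph \cite{EH}. Two old problems ask how much more it has to contain. They concern the following statements.

\begin{defn}
Let $\kappa$ be an uncountable cardinal.
\begin{enumerate}
\item $\slow(\kappa)$ asserts that for every $f:\omega\to\omega$ there is an uncountably chromatic graph $\mathcal G$ of size $\kappa$ with $f_{\mathcal G}(k)\ge f(k)$ for all large $k$.
\item $\taylor(\kappa)$ asserts that for every uncountably chromatic graph $\mathcal G$ of size $\kappa$ and every cardinal $\lambda$, there is a graph of chromatic number $>\lambda$ all of whose finite subgraphs are isomorphic to subgraphs of $\mathcal G$.
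\end{enumerate}
\end{defn}

Erd\H{o}s, Hajnal and Szemer\'edi \cite{EHSz} asked whether $f_{\mathcal G}$ can grow arbitrarily fast for uncountably chromatic $\mathcal G$. Komj\'ath and Shelah \cite{KS2} forced $\slow(\aleph_1)$, and raised the possibility of turning their proof into a $\zfc$ argument. Lambie-Hanson \cite{LH} then proved $\slow(2^{\aleph_1})$ in $\zfc$, and asked \cite[\S6]{LH} whether $\slow(\aleph_1)$ is a theorem of $\zfc$ as well. We show that it is not.

Write $\fa$ for the forcing axiom for Baumgartner's posets that add a club to $\omega_1$ with finite conditions (Definition~\ref{fa}). It follows from the Proper Forcing Axiom, and it is consistent relative to $\zfc$.

\begin{THMA}
There is a computable function $f:\omega\to\omega$ such that, if $\fa$ holds, then every graph $\mathcal G$ of size and chromatic number $\aleph_1$ satisfies $f_{\mathcal G}(k)\le f(k)$ for all large $k$.

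In particular, $\slow(\aleph_1)$ is independent of $\zfc$.
\end{THMA}

As $\fa$ is consistent with $2^{\aleph_1}=\aleph_2$, the size $2^{\aleph_1}$ in Lambie-Hanson's theorem is consistently the least possible.

Taylor's conjecture \cite{Taylor,EHSh} is the statement that $\taylor(\kappa)$ holds for all $\kappa$. Komj\'ath and Shelah \cite[Theorem~3]{KS2} proved that $\taylor(\aleph_1)$ consistently fails. We supply the other direction.

\begin{THMB}
If $\zfc$ is consistent, then so is $\zfc+\taylor(\aleph_1)$. In particular, $\taylor(\aleph_1)$ is independent of $\zfc$.
\end{THMB}

Both results come from a structure theorem. In Subsection~\ref{classes}, we associate with each member $e$ of a countable set of \emph{types} a class $\K_e$ of finite graphs with some additional structure.

\begin{THMC}
Assume $\fa$. For every graph $\mathcal G$ of size and chromatic number $\aleph_1$, there is a type $e$ such that $\mathcal G$ contains a copy of every graph from $\K_e$.
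\end{THMC}

The proof of Theorem C has a parallel in the analysis of the $C$-sequence graph by Lambie-Hanson and Rinot \cite{LHR}. Each vertex of that graph carries a club, and an edge requires the club of one end to sit in a gap of the club of the other. Its chromatic number is then governed by two opposite phenomena. A club that threads the sequence produces a coloring with few colors \cite[Lemma~2.11(2)]{LHR}, whereas a sequence that \emph{captures} enough sets produces a monochromatic edge \cite[Lemma~2.13]{LHR}.

A similar picture arises here for a graph that comes with no $C$-sequence at all. A generic club assigns a finite ladder to each vertex, and edges are classified by the way their two ladders sit in each other's gaps. If no class has a suitable capturing property, the club produces a countable coloring. Otherwise there is a capturing class, and the essential point is that it is described by a single \emph{finite} pattern.

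The closest earlier result is that of Komj\'ath and Shelah \cite{KS1}, who proved the analogue of Theorem C for graphs of size and chromatic number $\lambda^+$ when $\lambda^{\aleph_0}=\lambda$. Their hypothesis excludes $\omega_1$, where the conclusion can fail \cite{KS2}. The classes $\K_e$ are a version of their classes $\K^{n,e}$, and Theorem~\ref{generic} is a version of their forcing construction; we claim no novelty for these two ingredients. The use of a generic club as in Subsection~\ref{clubs} is what allows us to reach $\omega_1$.

\subsection*{Organization of this paper}
Section~\ref{sec2} recalls known results, defines the classes $\K_e$, and shows by forcing that they support large chromatic numbers. Section~\ref{sec3} treats an arbitrary graph on $\omega_1$, and ends with the proof of Theorem C. In Section~\ref{sec4}, we derive Theorems A and B, and show that Martin's Axiom cannot replace $\fa$.

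\subsection*{Notation}
Subgraphs need not be induced. For a well-ordered set $a$, we write $a(i)$ for its $i^{\text{th}}$ element, counting from $0$, and $a[I]:=\{a(i)\mid i\in I\}$. For subsets $b,b'$ of a linear order, $b<b'$ means that every element of $b$ is below every element of $b'$. Elementary submodels are submodels of $(H(\theta),\in)$ for a sufficiently large regular $\theta$. We fix distinct reals $\langle r_\alpha\mid\alpha<\omega_1\rangle$ in ${}^\omega2$, and injections $\varphi_\beta:\beta\to\omega$ for $\beta<\omega_1$.

\section{Classes of finite subgraphs}\label{sec2}

We begin with some context.

\begin{results}[Unavoidable finite subgraphs]\hfill
\begin{itemize}
\item (Erd\H{o}s--Hajnal--Shelah, \cite{EHSh}) An uncountably chromatic graph contains all sufficiently long odd cycles.
\item (Hajnal--Komj\'ath, \cite{HK}) It need not contain all finite subgraphs of any shift graph.
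\item (Komj\'ath--Shelah, \cite{KS1}) If $\lambda^{\aleph_0}=\lambda$, then a graph of size and chromatic number $\lambda^+$ contains all members of one of countably many fixed classes.
\end{itemize}
\end{results}

\begin{results}[Slow growth]\hfill
\begin{itemize}
\item (Komj\'ath--Shelah, \cite{KS2}) $\slow(\aleph_1)$ is consistent.
\item (Lambie-Hanson, \cite{LH}) $\slow(2^{\aleph_1})$ holds, and $\diamondsuit$ implies $\slow(\aleph_1)$.
\item (Lambie-Hanson--Uhrik, \cite{LHU}) $\slow(\aleph_1)$ holds after adding a Cohen real to a model of \emph{disjoint type guessing}. This weakening of club guessing is itself independent of $\zfc$.
\end{itemize}
\end{results}

\subsection{Interlacing}

\begin{defn}
For a positive integer $n$, an \emph{$n$-type} is a function $e:2n\to2$ that takes each value $n$ times. A \emph{type} is an $n$-type for some $n$.

Let $\sigma_0,\sigma_1$ be increasing $n$-sequences of nonempty subsets of a linear order. We say that $(\sigma_0,\sigma_1)$ \emph{has type $e$} if their $2n$ terms can be listed as $b_0<\dots<b_{2n-1}$ with $b_k$ a term of $\sigma_{e(k)}$ for all $k<2n$.
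\end{defn}

\begin{defn}
Let $T$ be a linearly ordered set and $a\in[T]^n$. The \emph{root} of $(a,T)$ is $\{t\in T\mid t<a(0)\}$. Its \emph{blocks} are the sets $\{t\in T\mid a(i)\le t<a(i+1)\}$ for $i<n-1$, followed by $\{t\in T\mid a(n-1)\le t\}$.

For sets of ordinals $a_0\s s_0$ and $a_1\s s_1$, we say that $(a_0,s_0)$ and $(a_1,s_1)$ are \emph{$e$-interlaced} if they have the same root and their sequences of blocks form a pair of type $e$.
\end{defn}

Suppose that $\lambda$ is regular and uncountable, and that $\Phi$ is a set of increasing $n$-sequences of nonempty bounded subsets of $\lambda$. Put $\Phi_n:=\Phi$. For $i<n$, let $\Phi_i$ consist of all $i$-sequences $\sigma$ such that for every $\xi<\lambda$ there is $b$ with $\min(b)>\xi$ and $\sigma^\frown\langle b\rangle\in\Phi_{i+1}$. Call $\Phi$ \emph{wide} if the empty sequence is in $\Phi_0$. The next lemma is a standard argument; compare \cite[\S3]{LH}.

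\begin{lemma}\label{wide}
\begin{enumerate}
\item Suppose that $\langle b_i\mid i<n\rangle\in\Phi$, and that for each $i<n$ there is an elementary submodel $M_i$ with $\lambda,\Phi,b_0,\dots,b_{i-1}\in M_i$ and $M_i\cap\lambda\s\min(b_i)$. Then $\Phi$ is wide.
\item If $\Phi^0$ and $\Phi^1$ are wide, then for every $n$-type $e$ some pair in $\Phi^0\times\Phi^1$ has type $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By downward induction, we check that $\langle b_j\mid j<i\rangle\in\Phi_i$. If this holds for $i+1$ and fails for $i$, then some $\xi\in M_i\cap\lambda$ witnesses the failure. But $\min(b_i)>\xi$, which is a contradiction.

(2) Start with two empty sequences. At step $k<2n$, extend sequence number $e(k)$ by a set lying above all sets chosen so far, keeping it in $\bigcup_i\Phi^{e(k)}_i$.
\end{proof}

\subsection{Configurations}\label{classes}
Throughout this subsection and the next, fix an $n$-type $e$.

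\begin{defn}
A \emph{configuration} is a triple $H=(T,V,F)$ in which $T$ is a linearly ordered set, $V\s[T]^n$, distinct members of $V$ have distinct maxima, and $F\s[V]^2$. The \emph{graph of $H$} is $(V,F)$.

A \emph{subconfiguration} of $H$ is a configuration $(T',V',F')$ with $T'\s T$, $V'\s V$ and $F'\s F$. An \emph{embedding} is an isomorphism onto a subconfiguration.
\end{defn}

Thus a vertex is a ladder of length $n$. We need two ways of doubling a configuration $H=(T,V,F)$. Given a proper initial segment $R$ of $T$, take two copies of $T$ and identify them along $R$. Call the resulting set $T^*$, and let $\iota_0,\iota_1:T\to T^*$ be the two inclusions. Let $V^*$ and $F^*$ consist of the images of the members of $V$ and $F$ under $\iota_0$ and $\iota_1$.\begin{defn}
\begin{enumerate}
\item The \emph{copy of $H$ over $R$} is $(T^*,V^*,F^*)$, where $T^*$ is ordered so that $R<\iota_0[T\setminus R]<\iota_1[T\setminus R]$.
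\item For $v\in V$, let $R$ be the root of $(v,T)$, and let $\langle B_i\mid i<n\rangle$ be its blocks. The \emph{$e$-join of $H$ at $v$} is
\[\bigl(T^*,\ V^*,\ F^*\cup\{\{\iota_0[v],\iota_1[v]\}\}\bigr),\]
where $R$ is an initial segment of $T^*$, and the pair $(\langle\iota_0[B_i]\mid i<n\rangle,\langle\iota_1[B_i]\mid i<n\rangle)$ has type $e$.
\end{enumerate}
In both cases, $\iota_0$ and $\iota_1$ are required to preserve the order.
\end{defn}

Both operations produce configurations. Indeed, if $\iota_0[v]$ and $\iota_1[w]$ have the same maximum, then that maximum lies in $R$, so that $v=w\s R$.

\begin{defn}
$\K_e$ is the least class of configurations that contains $(n,\{n\},\emptyset)$, the configuration with a single vertex, and is closed under isomorphisms, copies and $e$-joins. The graphs of its members are the \emph{graphs from $\K_e$}.

$\overline\K_e$ is the class of configurations each of whose finite subconfigurations embeds into a member of $\K_e$.
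\end{defn}

\begin{lemma}\label{closure}
$\overline\K_e$ is closed under unions of chains, copies, $e$-joins, and the addition of an isolated vertex consisting of $n$ new points above all old points.
\end{lemma}
\begin{proof}
The case of chains is clear. Let $H\in\overline\K_e$.

$\br$ A finite subconfiguration of the $e$-join of $H$ at $v$ lies in the $e$-join at $v$ of a finite subconfiguration $H_0$ of $H$. Let $\pi$ embed $H_0$ into $H_1\in\K_e$. Since $\pi$ respects the root and the blocks of $v$, the map $\iota_j(t)\mapsto\iota_j(\pi(t))$ embeds the $e$-join of $H_0$ at $v$ into the $e$-join of $H_1$ at $\pi[v]$.

$\br$ For a copy over $R$, argue in the same way. Choose $H_0$ to have a point outside $R$, let $t$ be its least such point, and copy $H_1$ over the set of points below $\pi(t)$.

$\br$ For the last operation, note that the copy of $H_1\in\K_e$ over $\emptyset$ has a vertex lying above the whole of the lower copy.
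\end{proof}

\subsection{Forcing constructions}
Let $\kappa$ be an infinite regular cardinal with $\kappa^{<\kappa}=\kappa$.

\begin{defn}
$\mathbb P(\kappa,e)$ consists of all $p=(T_p,V_p,F_p)\in\overline\K_e$ such that $T_p\in[\kappa^+]^{<\kappa}$, with the usual order. We let $q\le p$ iff $p$ is a subconfiguration of $q$. The \emph{generic graph} is the union of the graphs of the conditions in the generic filter.
\end{defn}

Every finite subgraph of the generic graph is isomorphic to a subgraph of a graph from $\K_e$.

\begin{thm}[cf.~\cite{KS1}]\label{generic}
$\mathbb P(\kappa,e)$ has size $\kappa^+$, is $\kappa$-closed, and has the $\kappa^+$-c.c. It forces that the generic graph has no proper coloring with $\kappa$ colors.
\end{thm}
\begin{proof}
The size is computed from $\kappa^{<\kappa}=\kappa$, and closure follows from Lemma~\ref{closure}. There are at most $\kappa$ isomorphism types of conditions. So, by the $\Delta$-system lemma, among any $\kappa^+$ conditions there are two isomorphic ones $p,q$ such that $R:=T_p\cap T_q$ satisfies $R<T_p\setminus R<T_q\setminus R$. Their union is isomorphic to the copy of $p$ over $R$, and hence is a common extension.

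Suppose that $p$ forces that $\dot c$ is a proper coloring of the generic graph with values in $\kappa$. Fix $\gamma<\kappa^+$ with $T_p\s\gamma$. For each $a\in[\kappa^+\setminus\gamma]^n$, use Lemma~\ref{closure} to find $q_a\le p$ that has $a$ as a vertex and decides $\dot c(a)$. Let $c_a<\kappa$ code the decided value together with the isomorphism type of $(q_a,a)$.

Take elementary submodels $M_0\in\dots\in M_{n-1}$ of size $\kappa$, closed under sequences of length $<\kappa$, such that $\kappa+1\s M_0$ and $M_0$ contains $\gamma$ and the map $a\mapsto(q_a,c_a)$. Put $a^*:=\{M_i\cap\kappa^+\mid i<n\}$, and let $R$ be the root of $(a^*,T_{q_{a^*}})$. Let $\Phi$ be the set of the sequences of blocks of those $(a,T_{q_a})$ that have root $R$ and satisfy $c_a=c_{a^*}$. Then $\Phi\in M_0$, and the first $i$ blocks of $(a^*,T_{q_{a^*}})$ belong to $M_i$. By Lemma~\ref{wide}, $\Phi$ is wide, and there are $a,b$ with $c_a=c_b$ such that $(a,T_{q_a})$ and $(b,T_{q_b})$ are $e$-interlaced.

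The isomorphism from $q_a$ to $q_b$ sends $a$ to $b$, so it fixes $R$ pointwise. Thus the union of $q_a$ and $q_b$, with the edge $\{a,b\}$ added, is isomorphic to the $e$-join of $q_a$ at $a$. It is therefore a condition below $p$, and it forces that $\{a,b\}$ is a monochromatic edge. This is a contradiction.
\end{proof}

\begin{cor}\label{unbounded}
The graphs from $\K_e$ have unbounded chromatic numbers.
\end{cor}
\begin{proof}
Force with $\mathbb P(\omega,e)$. The generic graph has infinite chromatic number, so by the de Bruijn--Erd\H{o}s theorem its finite subgraphs have unbounded chromatic numbers. Hence the corollary holds in the extension. It is an arithmetical statement, so it holds in the ground model.
\end{proof}

\section{Graphs on $\omega_1$}\label{sec3}

Throughout this section, $\mathcal G=(\omega_1,E)$ is an arbitrary graph. For positive $n<\omega$, let
\[L_n:=\{(a,x)\mid a\in[\omega_1]^n,\ \max(a)\le x<\omega_1\}.\]
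An element of $L_n$ is a vertex $x$ of $\mathcal G$ together with a ladder leading up to it.

\subsection{Capturing}

\begin{defn}\label{capturing}
Let $X\s L_n$, and let $e$ be an $n$-type.

A \emph{marking} of $X$ assigns to each $u=(a,x)\in X$ a number $c_u<\omega$ and a finite set $s_u\s\omega_1$ with $a\cup\{x\}\s s_u$.

Given a marking and a club $C\s\omega_1$, an \emph{$e$-edge over $C$} is a pair of elements $u_0=(a_0,x_0)$ and $u_1=(a_1,x_1)$ of $X$ such that:
\begin{itemize}
\item $\{x_0,x_1\}\in E$ and $a_0\cup a_1\s C$;
\item $c_{u_0}=c_{u_1}$;
\item $(a_0,s_{u_0})$ and $(a_1,s_{u_1})$ are $e$-interlaced.
\end{itemize}
We say that $X$ is \emph{$e$-capturing} if every marking of $X$ has an $e$-edge over every club.
\end{defn}

\begin{lemma}\label{ideal}
If $X$ is $e$-capturing and $Y\s X$, then $Y$ or $X\setminus Y$ is $e$-capturing.
\end{lemma}
\begin{proof}
Otherwise, take markings and clubs witnessing the two failures. We may assume that the numbers $c_u$ are even on $Y$ and odd on $X\setminus Y$. The union of the two markings has no $e$-edge over the intersection of the two clubs.
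\end{proof}

\begin{defn}
Let $H=(T,V,F)$ be a finite configuration, $X\s L_n$, and $C\s\omega_1$ a club. A \emph{realization of $H$ in $X$ over $C$} consists of an increasing map $h:T\to C$ and ordinals $\langle x_w\mid w\in V\rangle$ such that:
\begin{enumerate}
\item $(h[w],x_w)\in X$ for all $w\in V$;
\item $x_w<h(t)$ whenever $w\in V$ and $t>\max(w)$;
\item $\{x_w,x_{w'}\}\in E$ for all $\{w,w'\}\in F$.
\end{enumerate}
\end{defn}

Distinct vertices of $H$ have distinct maxima. So, by Clauses (1) and (2), the map $w\mapsto x_w$ is injective, and it embeds the graph of $H$ into $\mathcal G$ as a subgraph.

\begin{thm}\label{realize}
Let $e$ be an $n$-type. Every $H\in\K_e$ has a realization in every $e$-capturing $X\s L_n$ over every club $C\s\omega_1$.
\end{thm}
\begin{proof}
We proceed by induction on the construction of $H$, for all $X$ and $C$ simultaneously. An $e$-capturing set has an element $(a,x)$ with $a\s C$, which takes care of the configuration with a single vertex. Suppose now that the assertion holds for $H=(T,V,F)$, where we may assume that $T\s\omega$. Fix $X$ and $C$.

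\medskip
$\br$ Consider the copy of $H$ over $R$, and let $t^*:=\min(T\setminus R)$. Choose a club $C'\s C$ each of whose elements is of the form $M\cap\omega_1$ for a countable elementary submodel $M$ containing $\mathcal G$, $X$ and $C$. Take a realization $\rho=(h,\langle x_w\mid w\in V\rangle)$ of $H$ in $X$ over $C'$, and such a model $M$ with $M\cap\omega_1=h(t^*)$.

By the \emph{lower part} of a realization, we mean $h\restriction R$ together with $\langle x_w\mid w\s R\rangle$. By Clause~(2), the lower part of $\rho$ belongs to $M$. For each $\xi\in M\cap\omega_1$, there is a realization of $H$ in $X$ over $C$ that has this lower part and sends $t^*$ above $\xi$, namely $\rho$. By elementarity, there is such a realization for every $\xi<\omega_1$. Let $\rho'$ be one for some $\xi$ exceeding all ordinals occurring in $\rho$. Using $\rho$ on the first copy of $H$ and $\rho'$ on the second, we obtain a realization of the copy of $H$ over $R$.

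\medskip
$\br$ Consider the $e$-join of $H$ at $v\in V$. Let $Y$ be the set of $u\in X$ that are not of the form $(h[v],x_v)$ for any realization of $H$ in $X$ over $C$.

\begin{claim}
$X\setminus Y$ is $e$-capturing.
\end{claim}
\begin{proof}
If not, then $Y$ is $e$-capturing by Lemma~\ref{ideal}. By the induction hypothesis, $H$ has a realization in $Y$ over $C$. This is also a realization in $X$, and $(h[v],x_v)\in Y$, contrary to the definition of $Y$.
\end{proof}

For each $u\in X\setminus Y$, pick a realization $(h^u,\langle x^u_w\mid w\in V\rangle)$ of $H$ in $X$ over $C$ with $u=(h^u[v],x^u_v)$. Put
\[s_u:=h^u[T]\cup\{x^u_w\mid w\in V\}.\]
Let $c_u<\omega$ code the position of each $h^u(t)$ and each $x^u_w$ in the increasing enumeration of $s_u$. This is a marking of $X\setminus Y$, so it has an $e$-edge $(u_0,u_1)$.

Let $R$ and $\langle B_i\mid i<n\rangle$ be the root and the blocks of $(v,T)$. By Clauses (1) and (2), the root of $(h^u[v],s_u)$ is $h^u[R]\cup\{x^u_w\mid w\s R\}$, and its $i^{\text{th}}$ block is
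\[h^u[B_i]\cup\{x^u_w\mid\max(w)\in B_i\}.\]
The roots associated with $u_0$ and $u_1$ are equal, and $c_{u_0}=c_{u_1}$, so the two realizations have the same lower part. We may therefore define $h(\iota_j(t)):=h^{u_j}(t)$ and $x_{\iota_j[w]}:=x^{u_j}_w$ for $j<2$.

The two sequences of blocks form a pair of type $e$, so $h$ is increasing on the $e$-join, and Clause~(2) holds. Clause~(1) is inherited, and so is Clause~(3) for the old edges. The one new edge is sent to $\{x^{u_0}_v,x^{u_1}_v\}$, which is in $E$ since $(u_0,u_1)$ is an $e$-edge.
\end{proof}

\subsection{Colorings from a generic club}\label{clubs}
We use a form of Baumgartner's poset \cite{Baum}.

\begin{defn}\label{fa}
For a club $C\s\omega_1$, let $\mathbb B_C$ consist of all finite functions $p$ such that:
\begin{itemize}
\item $0\in\dom(p)\s C\cup\{0\}$;
\item $\alpha\le p(\alpha)<\omega_1$ for all $\alpha\in\dom(p)$;
\item $p(\alpha)<\beta$ whenever $\alpha<\beta$ are in $\dom(p)$.
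\end{itemize}
Let $q\le p$ iff $\dom(q)\supseteq\dom(p)$ and $q(\alpha)\ge p(\alpha)$ for all $\alpha\in\dom(p)$.

$\fa$ asserts that for every club $C\s\omega_1$ and every family of $\aleph_1$ dense subsets of $\mathbb B_C$, some filter meets all members of the family.
\end{defn}

The poset $\mathbb B_C$ is proper. To see this, let $M$ be a countable elementary submodel containing $C$ and a condition $p$, and put $\delta:=M\cap\omega_1$. If $q\le p\cup\{(\delta,\delta)\}$, then $q\restriction\delta\in M$, and any extension of $q\restriction\delta$ in $M$ is compatible with $q$. So $p\cup\{(\delta,\delta)\}$ is $M$-generic.

\begin{thm}\label{color}
Assume $\fa$. If $\chr(\mathcal G)=\aleph_1$, then there are $n$ and an $n$-type $e$ such that $L_n$ is $e$-capturing.
\end{thm}
\begin{proof}
Suppose that there are no such $n$ and $e$. We shall color $\mathcal G$ with countably many colors.

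For each $n$ and each $n$-type $e$, fix a club $C_e$ and a marking $u\mapsto(c^e_u,s^e_u)$ of $L_n$ that has no $e$-edge over $C_e$. For $x<\omega_1$ and a finite set $a$ with $0\in a\s x+1$, let
\[s(a,x):=\{x\}\cup\bigcup\bigl\{s^e_{(a\setminus a(j),x)}\bigm| 1\le j<|a|,\ e\text{ is an }(|a|-j)\text{-type}\bigr\}.\]
Here $a\setminus a(j)$ is the final segment of $a$ starting at $a(j)$. Note that $s(a,x)$ is finite. For each $x$ there are only countably many such $a$, so we may fix a club $C\s\bigcap_eC_e$ such that $s(a,x)\s\delta$ whenever $x<\delta\in C$.

Say that $p\in\mathbb B_C$ \emph{serves} $x$ if, for $a:=\dom(p)\cap(x+1)$, we have
\[s(a,x)\s\bigcup_{\alpha\in a}[\alpha,p(\alpha)].\]

\begin{claim}
For every $x<\omega_1$, the set of conditions that serve $x$ is dense.
\end{claim}
\begin{proof}
Given $p$, put $a:=\dom(p)\cap(x+1)$. For $\xi\in s(a,x)$, let $\alpha_\xi$ be the largest element of $a$ that is $\le\xi$. Suppose that $\beta\in\dom(p)$ is above $\alpha_\xi$. If $\beta\in a$, then $\xi<\beta$ by the choice of $\alpha_\xi$. Otherwise $x<\beta\in C$, and $\xi<\beta$ by the choice of $C$. So we may increase the values of $p$, without changing its domain, to obtain a condition $q$ with $q(\alpha_\xi)\ge\xi$ for all $\xi\in s(a,x)$. This $q$ serves $x$.
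\end{proof}

For every $\xi<\omega_1$, the set of $p$ with $\dom(p)\not\s\xi$ is dense as well. Let $g$ be a filter meeting all of these dense sets. Then $D:=\bigcup_{p\in g}\dom(p)$ is unbounded in $\omega_1$. For $\alpha\in D$, write $\alpha':=\min(D\setminus(\alpha+1))$ and $I_\alpha:=[\alpha,\alpha')$. Since $g$ is a filter, $p(\alpha)<\alpha'$ whenever $p\in g$ and $\alpha\in\dom(p)$.

For each $x<\omega_1$, choose $p\in g$ that serves $x$, and put $a_x:=\dom(p)\cap(x+1)$. Then
\begin{equation}\tag{$*$}
s(a_x,x)\s\bigcup_{\alpha\in a_x}I_\alpha.
\end{equation}
In particular, $x\in I_{\max(a_x)}$. Writing $a:=a_x$ and $m:=|a|$, let the color of $x$ consist of the following data:
\begin{enumerate}
\item[(i)] the sequence $\langle r_{a(i)}\restriction\ell\mid i<m\rangle$, where $\ell$ is least such that its terms are distinct;
\item[(ii)] the array $\langle\varphi_{a(j)}(a(i))\mid i<j<m\rangle$;
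\item[(iii)] the number $\varphi_{\max(a)'}(x)$;
\item[(iv)] for each $j$ with $1\le j<m$ and each $(m-j)$-type $e$, the number $c^e_u$ and the sequence $\langle\varphi_{a(i)'}[s^e_u\cap I_{a(i)}]\mid i<j\rangle$, where $u:=(a\setminus a(j),x)$.
\end{enumerate}
There are only countably many colors, so the next claim gives the desired contradiction.

\begin{claim}
If $x_0\neq x_1$ have the same color, then $\{x_0,x_1\}\notin E$.
\end{claim}
\begin{proof}
Write $a_0:=a_{x_0}$ and $a_1:=a_{x_1}$, and let $m$ be their common size. By (i), if $a_0(i)=a_1(j)$, then $i=j$. By (ii), if $a_0(j)=a_1(j)$, then $a_0(i)=a_1(i)$ for all $i<j$. By (iii), $a_0\neq a_1$. Finally, $a_0(0)=0=a_1(0)$.

Thus there is $j$ with $1\le j<m$ such that $a_0$ and $a_1$ have the same first $j$ elements, while $b_0:=a_0\setminus a_0(j)$ and $b_1:=a_1\setminus a_1(j)$ are disjoint subsets of $C$. Let $e$ be the $(m-j)$-type such that the $k^{\text{th}}$ element of $b_0\cup b_1$ belongs to $b_{e(k)}$ for all $k$. For $i<2$, put $u_i:=(b_i,x_i)$ and $s_i:=s^e_{u_i}$.

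By (iv), $c^e_{u_0}=c^e_{u_1}$. By $(*)$, the root of $(b_i,s_i)$ is the intersection of $s_i$ with $I_{a_0(0)}\cup\dots\cup I_{a_0(j-1)}$. So, again by (iv), the two roots are equal. Also by $(*)$, the block of $(b_i,s_i)$ that starts at $\beta\in b_i$ is contained in $I_\beta$. As $I_\beta<I_\gamma$ for all $\beta<\gamma$ in $D$, it follows that $(b_0,s_0)$ and $(b_1,s_1)$ are $e$-interlaced.

If $\{x_0,x_1\}$ were in $E$, then $(u_0,u_1)$ would be an $e$-edge over $C_e$, and there is no such edge.
\end{proof}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem C]
We may assume that the vertex set is $\omega_1$. By Theorem~\ref{color}, some $L_n$ is $e$-capturing for some $n$-type $e$. Now apply Theorem~\ref{realize} with $X:=L_n$.
\end{proof}

\section{Consistency results}\label{sec4}

\begin{lemma}\label{model}
If $\gch$ holds, then some cardinal-preserving forcing extension satisfies $\fa$ and $2^\kappa=\kappa^+$ for all uncountable $\kappa$.
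\end{lemma}
\begin{proof}
Iterate posets of the form $\mathbb B_C$ with countable support for $\omega_2$ steps. The iterands are proper and of size $\aleph_1$. So, by \cite[Chapter~III]{Shelah}, the iteration is proper, has the $\aleph_2$-c.c., and has a dense subset of size $\aleph_2$. This gives the preservation of cardinals and the cardinal arithmetic.

By bookkeeping, we may arrange that every club $C$ of the final model is used at cofinally many stages. The poset $\mathbb B_C$ is absolute, and any $\aleph_1$ of its dense subsets appear at an intermediate stage. They are all met by the generic filter added at a later stage that uses $C$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The members of $\K_e$ can be effectively enumerated up to isomorphism, uniformly in $e$. Let $g(e,k)$ be the number of vertices of the first one whose graph has chromatic number at least $k$. By Corollary~\ref{unbounded}, $g$ is a total computable function. Put $f(0):=0$ and, for $k\ge1$,
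\[f(k):=\max\{g(e,k)\mid e\text{ is an }n\text{-type for some }n\le k\}.\]

Assume $\fa$, and let $\mathcal G$ have size and chromatic number $\aleph_1$. Let $e$ be an $n$-type given by Theorem C. Then $f_{\mathcal G}(k)\le g(e,k)\le f(k)$ for all $k\ge n$. So the function $k\mapsto f(k)+1$ witnesses the failure of $\slow(\aleph_1)$.

The independence now follows from Lemma~\ref{model} and the consistency of $\slow(\aleph_1)$ \cite{KS2}.
\end{proof}

For Theorem B, we add generic graphs at a proper class of cardinals; compare \cite[\S5]{LHR}.

\begin{proof}[Proof of Theorem B]
Let $W$ be a model given by Lemma~\ref{model}, and work in $W$. For each ordinal $\alpha$, let $\kappa_\alpha:=\aleph_{\omega\cdot\alpha+3}$, so that $\kappa_\alpha^{<\kappa_\alpha}=\kappa_\alpha$. Fix types $e_\alpha$ such that each type occurs for a proper class of $\alpha$. Let $\mathbb P$ be the Easton-support product of the posets $\mathbb P(\kappa_\alpha,e_\alpha)$, where the $\alpha^{\text{th}}$ factor is indexed by $\kappa_\alpha$. For each $\alpha$, we may write
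\[\mathbb P\cong\mathbb P_{<\alpha}\times\mathbb P(\kappa_\alpha,e_\alpha)\times\mathbb P_{>\alpha},\]
where $|\mathbb P_{<\alpha}|\le\aleph_{\omega\cdot\alpha+1}<\kappa_\alpha$ and $\mathbb P_{>\alpha}$ is $\kappa_\alpha^{++}$-closed. As in the proof of Easton's theorem \cite[Chapter~15]{Jech}, the extension $W^*$ by $\mathbb P$ is a model of $\zfc$. Let $g_\alpha$ be the generic filter on the $\alpha^{\text{th}}$ factor, and let $\mathcal G_\alpha$ be its generic graph.

\begin{claim}
In $W^*$, the graph $\mathcal G_\alpha$ has no proper coloring with values in $\kappa_\alpha$.
\end{claim}
\begin{proof}
The product of the first two factors has size $\kappa_\alpha^+$, and $\mathcal G_\alpha$ has at most $\kappa_\alpha^+$ vertices. So, by Easton's lemma, such a coloring would belong to the extension of $W[g_\alpha]$ by $\mathbb P_{<\alpha}$. In $W[g_\alpha]$, let $p\in\mathbb P_{<\alpha}$ force that $\dot c$ is such a coloring. To each vertex $v$, assign a pair $(q,i)$ such that $q\le p$ forces $\dot c(v)=i$. Adjacent vertices receive different pairs. This is a proper coloring with $\kappa_\alpha$ colors in $W[g_\alpha]$, contradicting Theorem~\ref{generic}.
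\end{proof}

Now let $\mathcal G\in W^*$ be an uncountably chromatic graph on $\omega_1$, and let $\lambda$ be a cardinal of $W^*$. Since $\mathbb P$ is $\aleph_3$-closed, $\mathcal G$ belongs to $W$, where it is also uncountably chromatic. By Theorem C in $W$, there is a type $e$ such that $\mathcal G$ contains every graph from $\K_e$. Choose $\alpha$ with $e_\alpha=e$ and $\kappa_\alpha\ge\lambda$. Then $\chr(\mathcal G_\alpha)>\lambda$ in $W^*$, and every finite subgraph of $\mathcal G_\alpha$ is isomorphic to a subgraph of $\mathcal G$. So $\taylor(\aleph_1)$ holds in $W^*$.

Its consistent failure is \cite[Theorem~3]{KS2}.
\end{proof}

We close by checking that new clubs are needed for Theorem A. Recall that \emph{club guessing} asserts the existence of sets $C_\delta$, for the nonzero limit $\delta<\omega_1$, each cofinal in $\delta$ and of order type $\omega$, such that every club in $\omega_1$ contains some $C_\delta$. It follows from $\diamondsuit$ and is preserved by c.c.c.\ forcing, so it is consistent with Martin's Axiom and $2^{\aleph_0}>\aleph_1$.

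For an $n$-type $e$, let $\mathcal S_e$ be the graph on $[\omega_1]^n$ in which $a$ and $b$ are adjacent iff $(a,a)$ and $(b,b)$ have sequences of blocks that form a pair of type $e$, in one order or the other.

\begin{fact}[Erd\H{o}s--Hajnal, {\cite[Theorem~7.4]{EH}}]\label{specker}
For every $\ell<\omega$, there is a type $e$ such that $\mathcal S_e$ has no odd cycle of length at most $\ell$.
\end{fact}

The following is a variation on the construction in \cite{LH}.

\begin{prop}
Club guessing implies $\slow(\aleph_1)$. In particular, $\fa$ cannot be replaced by Martin's Axiom in Theorems A and C.
\end{prop}
\begin{proof}
Let $f:\omega\to\omega$ be increasing. For each $k$, let $e_k$ be an $n_k$-type given by Fact~\ref{specker} for $\ell:=f(2^{k+2})$. Partition $\omega$ into consecutive intervals $J_k$ of length $n_k$. Define a graph $\mathcal G$ on the nonzero countable limit ordinals as follows. Given $\gamma\ne\delta$, let $k$ be the first place at which $r_\gamma$ and $r_\delta$ differ. Join $\gamma$ and $\delta$, by an edge of \emph{level} $k$, iff $C_\gamma[J_j]$ and $C_\delta[J_j]$ are adjacent in $\mathcal S_{e_j}$ for all $j\le k$.

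The edges of each level form a bipartite graph. The edges of level at least $k$ form a graph that maps homomorphically to $\mathcal S_{e_k}$, and so has no odd cycle of length at most $f(2^{k+2})$. Hence a subgraph with at most $f(2^{k+2})$ vertices is a union of $k+1$ bipartite graphs, and is $2^{k+1}$-colorable. Once we know that $\chr(\mathcal G)$ is infinite, this gives $f_{\mathcal G}(m)>f(m)$ for all $m\ge3$.

Call a set $X$ of vertices \emph{guessing} if every club contains $C_\delta$ for some $\delta\in X$. The non-guessing sets form a proper $\sigma$-ideal that contains all singletons. To show that $\mathcal G$ is uncountably chromatic, it thus suffices to find an edge inside a given guessing set $X$.

For $\sigma\in{}^{<\omega}2$, let $X_\sigma:=\{\delta\in X\mid\sigma\s r_\delta\}$. After discarding all non-guessing sets $X_\sigma$, at least two elements of $X$ remain. So there is $\sigma$, say of length $k$, such that $Y_0:=X_{\sigma^\frown\langle0\rangle}$ and $Y_1:=X_{\sigma^\frown\langle1\rangle}$ are both guessing. Put $n:=n_0+\dots+n_k$, and for $i<2$ let
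\[\Phi^i:=\bigl\{\langle\{C_\delta(t)\}\mid t<n\rangle\bigm|\delta\in Y_i\bigr\}.\]
There is $\delta\in Y_i$ such that each element of $C_\delta$ is $M\cap\omega_1$ for a countable elementary submodel $M$ containing $\Phi^i$. So $\Phi^i$ is wide, by Lemma~\ref{wide}(1). Applying Lemma~\ref{wide}(2) to the concatenation of $e_0,\dots,e_k$, we obtain an edge between $Y_0$ and $Y_1$.
\end{proof}

The graphs from $\K_e$ are considerably sparser than the finite subgraphs of $\mathcal S_e$, and our argument does not decide the following.

\begin{Q}
Does the Proper Forcing Axiom imply that every graph of size and chromatic number $\aleph_1$ contains all finite subgraphs of $\mathcal S_e$ for some type $e$?
\end{Q}

\end{document}
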